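# Nonconvex fronts in the plane homogenize in every stationary ergodic medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove almost sure homogenization in two dimensions, with no mixing or symmetry assumption on the stationary ergodic medium, for three classes of equations: curvature flows with positive forcing, quasilinear viscous Hamilton–Jacobi equations with nonconvex homogeneous Hamiltonians, and first-order equations with strictly star-shaped sublevel sets. Earlier theorems for these classes required finite range of dependence, periodicity or rotational symmetry. We also show that the result fails in every dimension $d\ge3$.

## 1. Introduction

### Setting

Consider
$$\partial_tu^\varepsilon+F(\varepsilon\nabla^2u^\varepsilon,\nabla u^\varepsilon,x/\varepsilon)=0\quad\text{in }\mathbb R^2\times(0,\infty),\qquad u^\varepsilon(\cdot,0)=g,\tag{1}$$
where
$$F(X,p,x)=-\operatorname{tr}\big(\sigma\sigma^T(p/|p|,x)X\big)+H(p,x).$$

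Fix constants $\Lambda$ and $(\Lambda_r)_{r>0}$. Let $\Omega$ be the set of environments $\omega=(\sigma,H)$ such that:

- $\sigma:S^1\times\mathbb R^2\to\mathbb R^{2\times n}$ is bounded by $\Lambda$ and is $\Lambda$-Lipschitz;
- $|H(0,\cdot)|\le\Lambda$, and $H$ is $\Lambda_r$-Lipschitz on $B_r\times\mathbb R^2$ for every $r$.

With locally uniform convergence, $\Omega$ is a compact metric space. Let $\mathbb P$ be a probability measure on $\Omega$ that is invariant and ergodic under the translations $\tau_x$, $x\in\mathbb R^2$. We assume that one of the following holds almost surely, with deterministic constants.

**(G) Geometric motions.** We have $\sigma(e,x)^Te=0$, the Hamiltonian is positively 1-homogeneous in $p$, and $H\ge c_0|p|$ with $c_0>0$.

**(V) Viscous homogeneous equations.** The Hamiltonian is positively homogeneous of degree $\gamma\ge1$, $H\ge c_0|p|^\gamma$, and the structural hypotheses of [AC, §1.2] hold. For $\gamma>1$ these only add that $\sigma$ and $H$ are $C^1$ [AC, Example 1]. For $\gamma=1$ they include the Lions–Souganidis coercivity condition.

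**(S) Star-shaped first-order equations.** We have $\sigma=0$, and $H\to\infty$ uniformly as $|p|\to\infty$. Also $H(p,x)\ge H(0,x)$, with the normalization $\operatorname{ess\,sup}H(0,0)=0$. Finally, for every $\mu>0$ and $\lambda<1$ there is $\mu'<\mu$ such that
$$H(p,x)\le\mu\ \Longrightarrow\ H(sp,x)\le\mu'\quad\text{for all }s\in[0,\lambda].$$

None of the three classes assumes convexity.

Solutions are viscosity solutions and may be discontinuous. At $p=0$ we use the envelopes $F_*$ and $F^*$. A solution of (1) must have both semicontinuous envelopes equal to $g$ at $t=0$, and $u^\varepsilon-g$ must be bounded on bounded time intervals. Perron's method provides such a solution when $g$ is uniformly continuous.

### Previous results

In general stationary ergodic media, homogenization is known for convex Hamiltonians with linear diffusion [So, RT, LS, KRV], for quasiconvex first-order equations [AS], and in dimension one [ATY, Ga, KY]. Without convexity it can fail already in the plane [Z, FS, FFZ]. Adding viscosity can also destroy it for quasiconvex Hamiltonians [J].

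For the classes above, the best results known to us are the following.

- Armstrong and Cardaliaguet [AC] treat (V) in all dimensions under **finite range of dependence**. They state that they do not know how to relax this assumption even to very quickly decaying correlations, apart from taking uniform limits of finite-range fields.
- Feldman and Souganidis [FS] treat strictly star-shaped first-order Hamiltonians under **finite range of dependence**.
- For planar curvature flow with positive forcing, Caffarelli and Monneau [CM] treat **periodic** media, and Feldman [Fe] treats media with **finite range of dependence**. Fischer and Ingmanns [FI] prove quantitative results for motion through random fields of obstacles, a regime we do not consider.
- Without mixing, Cardaliaguet and Souganidis [CS] treat homogeneous and geometric equations when the law is **radially symmetric**. For general laws they obtain homogenization only in certain directions.

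### New results

**Theorem 1.** Assume (G), (V) or (S). There are a deterministic continuous function $\overline H:\mathbb R^2\to[0,\infty)$ and an event of probability one on which the following holds. For every uniformly continuous $g$, any solutions $u^\varepsilon$ of (1) converge locally uniformly, as $\varepsilon\to0$, to the solution of
$$\partial_tu+\overline H(\nabla u)=0,\qquad u(\cdot,0)=g.\tag{2}$$
In case (G), $\overline H$ is 1-homogeneous and $\overline H\ge c_0|p|$.

For example, planar motion with normal velocity $-(\text{curvature})+c(x)$ homogenizes for every stationary ergodic, uniformly bounded and Lipschitz field $c\ge c_0>0$.

**Theorem 2.** For every $d\ge3$ there is a stationary ergodic equation on $\mathbb R^d$, with $\sigma=0$ and satisfying both (G) and (S), for which homogenization fails almost surely.

Theorem 1 gives no rate of convergence. Theorem 2 concerns the classes as a whole, and does not decide the case of isotropic forced curvature flow in $d\ge3$.

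### Method

The main idea comes from the work of Bahadoran, Guiol, Ravishankar and Saada [BGRS] on attractive particle systems on $\mathbb Z$ in a random environment. They study the translation invariant *joint* process of environment and configuration. Its extremal stationary laws determine the flux on a closed set of densities, and the flux is interpolated linearly across the gaps. Empirical measures that retain the environment then yield an almost sure limit.

We apply this scheme to the joint process of the environment and a solution of $F=\mu$. Its ergodic laws determine a compact set $K$ of slopes, and we fill the gaps of $K$ with chords. Related constructions appear in [CS] and [KY].

In [BGRS] the interpolation is justified by the ordering of particle configurations, which has no counterpart here. We replace it by a contact-set argument in the spirit of the Alexandrov–Bakelman–Pucci estimate (Section 5). This is the main new step.

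## 2. Deterministic tools

Fix an environment satisfying (G), (V) or (S). In each case $H(0,\cdot)\le0$.

A *$\mu$-subsolution* is a locally bounded upper semicontinuous viscosity subsolution of $F(\nabla^2v,\nabla v,x)=\mu$. A *$\mu$-supersolution* is defined symmetrically. We use the standard stability theorem, Perron's method and the theorem on sums [CIL].

In cases (V) and (S), *$L$-regular* means $L$-Lipschitz. In case (G) it means
$$|v(x)-v(y)|\le L(|x-y|+2).$$

For $\vartheta>0$ define the soft minimum
$$f_t(s)=-\vartheta^{-1}\log(e^{-\vartheta s}+e^{-\vartheta t}).$$
It is smooth, increasing and 1-Lipschitz in each variable, and
$$\min(s,t)-\vartheta^{-1}\log2\le f_t(s)<\min(s,t).$$
A related localization in sublevel sets is used in [AC].

**Lemma 3.** Let $\mu>0$.

(a) There is $c>0$ such that, if $v$ is a $\mu$-supersolution near $\overline B_\rho(x)$ and $\rho\ge1$, then $\min_{\overline B_\rho(x)}v\le v(x)-c\rho$.

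(b) If $v$ is a $\mu$-subsolution and $0<\lambda<1$, then $\lambda v$ is a $\mu'$-subsolution, where $\mu'<\mu$ does not depend on $v$. If $v$ is a $\mu$-supersolution and $\lambda>1$, then $\lambda v$ is a $\mu$-supersolution.

(c) Let $v$ be a $\mu$-subsolution, assumed $L$-Lipschitz in case (V). If $\vartheta=\vartheta(\mu,L)$ is small, then on each relatively compact open set $f_t(v)$ is a $\mu'$-subsolution for some $\mu'<\mu$.

*Proof.* (a) On the ball, the gradient and Hessian of $c|y-x|^2/\rho$ have size at most $2c$. For small $c$, the supersolution inequality therefore rules out an interior minimum of $v(y)+c|y-x|^2/\rho$. So the minimum is on the boundary, which gives the claim.

(b) In cases (G) and (V) we have $F(\lambda X,\lambda p,x)\le\lambda F(X,p,x)$ for $0<\lambda\le1$, and likewise for both envelopes. In case (S) use the hypothesis. This proves the first statement. The second follows from the contrapositive, with $1/\lambda$ in place of $\lambda$.

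(c) Write a test function touching $f_t(v)$ from above as $f_t(\psi)$, so that $\psi$ touches $v$ from above. Put $\lambda=f_t'(\psi)\in(0,1)$ at the contact point. The gradient and Hessian of $f_t(\psi)$ are
$$\lambda\nabla\psi\qquad\text{and}\qquad\lambda\nabla^2\psi-\vartheta\lambda(1-\lambda)\nabla\psi\otimes\nabla\psi.$$
The last term does not affect $F_*$ in cases (G) and (S). In case (V) it adds at most $\vartheta(1-\lambda)\Lambda^2L^2$, which is at most $(1-\lambda)\mu/2$ for small $\vartheta$. Since $\lambda$ is locally bounded away from $1$, the inequalities used in (b) finish the proof. ∎

### A doubling estimate

Let $u$ be a $\mu'$-subsolution and $v$ a $\mu$-supersolution, with $\mu>0$. In one of the two inequalities, we allow the gradient and Hessian arguments to be shifted by continuous terms of size at most $\kappa$.

Suppose that $u(x)-v(y)-\frac\alpha4|x-y|^4$ has a local maximum at $(x,y)$, where $\alpha\ge1$. Put $z=x-y$ and $q=\alpha|z|^2z$, and suppose $|z|\le C$. In cases (V) and (S), suppose also that $u$ or $v$ is $L$-Lipschitz, so that $|q|\le L$. We claim that, for a small constant $c>0$,
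$$\kappa\le c\alpha^{-1/2}\quad\Longrightarrow\quad\mu-\mu'\le C\big(\alpha|z|^4+|z|+\kappa+\alpha\kappa^2\big).\tag{3}$$

Indeed, testing $v$ with the quartic gives $\mu\le C(\alpha|z|^2+\kappa)$. Hence $\alpha|z|^2$ is bounded below by a positive constant. It follows that $|q|\ge c'\alpha^{-1/2}\ge2\kappa$.

The theorem on sums gives matrices $X,Y$ in the closed jets of $u,v$ such that
$$X\zeta\cdot\zeta-Y\zeta'\cdot\zeta'\le C\alpha|z|^2|\zeta-\zeta'|^2\quad\text{for all }\zeta,\zeta'.$$
Apply this to the columns of the two matrices $\sigma$. The second-order terms then contribute at most
$$C\alpha|z|^2\big(|z|+\kappa/|q|\big)^2+C\kappa\le C(\alpha|z|^4+\alpha\kappa^2+\kappa)$$
to $\mu-\mu'$. The Hamiltonians contribute at most $C(\kappa+(1+|q|)|z|)$. This proves (3).

**Lemma 4.** Let $u$ be a $\mu'$-subsolution and $v$ a $\mu$-supersolution in an open set $O$, with $\mu>\max(\mu',0)$. In cases (V) and (S), assume that one of them is Lipschitz. Then the set of maximizers of $u-v$ over $O$ cannot be nonempty and compact.

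*Proof.* Otherwise, double the variables on a compact neighbourhood of that set. As $\alpha\to\infty$, the maximizers are eventually interior and $\alpha|z|^4\to0$. This contradicts (3) with $\kappa=0$. ∎

### Perturbed test functions

From now on $N=1/\varepsilon$ runs through an arbitrary fixed sequence tending to infinity.

Call $p$ a *$\mu$-subslope* if there is $L$ with the following property. For every $r$ there are $L$-regular $\mu$-subsolutions $v_N$ in $B_{rN}$ such that
$$N^{-1}v_N(Nx)\to p\cdot x\quad\text{uniformly in }B_r.$$
Define *$\mu$-superslopes* in the same way, using supersolutions.

The next lemma is a version of Evans's perturbed test function method [E] that needs no small-scale continuity.

**Lemma 5.** Let $\mu,\delta>0$.

(a) Let $p$ be a $\mu$-superslope. There is $\kappa>0$ with the following property. Suppose $u^\varepsilon$ are locally uniformly bounded subsolutions of the equation in (1) on an open set, with upper half-relaxed limit $\overline u$. If $\phi$ is smooth and $\overline u-\phi$ has a local maximum at a point where $|\nabla\phi-p|<\kappa$, then $\partial_t\phi+\mu\le\delta$ there.

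(b) If $p$ is a $\mu$-subslope, the corresponding statement holds for supersolutions, their lower half-relaxed limit and local minima. The conclusion is $\partial_t\phi+\mu\ge-\delta$.

*Proof.* We prove (a). Suppose the conclusion fails. We may assume that the maximum is strict over a closed cylinder $Q$ centred at the point, and that on $Q$
$$|\nabla\phi-p|\le\kappa,\qquad\partial_t\phi\ge\delta-\mu.$$
Put
$$U(x,t)=Nu^\varepsilon(x/N,t/N),\qquad\psi(x,t)=N\phi(x/N,t/N)-p\cdot x.$$
For large $N$ we have $|\nabla\psi|,|\nabla^2\psi|\le\kappa$ on $NQ$. Take $v_N$ from the definition of a superslope, with $r$ large. For $\alpha\ge1$ let
$$M(\alpha)=\max_{(x,t)\in NQ,\ |y-x|\le N}\Big\{U(x,t)-\psi(x,t)-v_N(y)-\tfrac\alpha4|x-y|^4\Big\}.$$

By the regularity of $v_N$, every maximizer has $|x-y|\le C$, and
$$0\le M(\alpha)-\max_{NQ}(U-\psi-v_N)\le C,$$
where $C$ depends only on $L$. Moreover,
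$$U-\psi-v_N=N(u^\varepsilon-\phi)(\cdot/N)+o(N).$$
Since the maximum of $\overline u-\phi$ is strict, there are arbitrarily large $N$ for which all maximizers, for all $\alpha\ge1$, are interior. Fix such an $N$.

At a maximizer for $\alpha\ge2$ we have $M(\alpha/2)-M(\alpha)\ge\alpha|z|^4/8$. Summing over $\alpha=2,4,\dots,2^J$ shows that $\alpha|z|^4\le C/J$ for one of these values.

For this $\alpha$, apply the doubling estimate to $U-\psi$ and $v_N$. The theorem on sums is used in the variables $(x,t)$ and $y$. The time component of the resulting jet of $U-\psi$ is zero, so (3) applies with $\mu'=\mu-\delta$. For $\kappa\le c2^{-J/2}$ it gives
$$\delta\le C\big(J^{-1/4}+\kappa+2^J\kappa^2\big).$$
This is false if we first choose $J$ large and then $\kappa$ small.

For (b), exchange the roles of the two functions. The supersolution inequality then has level $\mu+\delta>0$, so (3) applies again. ∎

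## 3. Solutions in half-planes

Given $\mu$ and $L$, call an $L$-Lipschitz function $\xi:\mathbb R^2\to\mathbb R$ a *profile in the open set $O$* if there are a $\mu$-subsolution $\xi^+$ and a $\mu$-supersolution $\xi^-$ in $O$ with
$$|\xi^\pm-\xi|\le L.$$
In cases (V) and (S) we require $\xi^\pm=\xi$. In every case $\xi^\pm$ are $L$-regular.

Taking half-relaxed limits shows that being a profile is preserved under locally uniform convergence of both $\xi$ and the environment.

**Proposition 6.** For each $\mu>0$ there is a deterministic $L$ such that every open half-plane $\Pi$ admits a profile $\xi\ge0$ in $\Pi$ that vanishes outside $\Pi$. Moreover,
$$\xi(x)\ge c\operatorname{dist}(x,\Pi^c)-C.\tag{4}$$

*Proof.* The bound (4) follows from $\xi\ge0$ and Lemma 3(a), so only existence needs proof.

In case (V), it is proved in [AC, Appendix A] that the problem $F=\mu$ in $\Pi$, with zero boundary values, has a nonnegative solution whose Lipschitz constant depends only on $\mu$ and the structural constants. This result is deterministic.

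In case (S), apply Perron's method between a small and a large multiple of $\operatorname{dist}(\cdot,\Pi^c)$. Coercivity gives the Lipschitz bound.

In case (G), we need a large-scale Lipschitz estimate. The idea is due to [CM] and [Fe], and we give a direct proof for our class.

*Barriers.* Here $\sigma\sigma^T(e,x)$ is a multiple of $e^\perp\otimes e^\perp$, with coefficient in $[0,\Lambda^2]$. Set
$$R=8\Lambda^2/c_0,\qquad k=3\mu/c_0.$$
Suppose $\zeta$ is smooth, $|\nabla\zeta|\ge1$, and its level curves have curvature at most $4/R$. Then $F(\nabla^2\zeta,\nabla\zeta,x)\ge c_0/2$. So $k\zeta$ and $2k\zeta$ are strict classical $\mu$-supersolutions.

This applies to $|x-y|$ outside $B_{R/4}(y)$. It also applies to
$$\zeta_0(x)=x_2-\frac R\pi\log\sin\frac{\pi x_1}R,\qquad0<x_1<R,$$
whose level curves have curvature at most $\pi/R$.

*The exterior of a disc.* Let $S$ be a closed disc of radius at least $2R$. Perron's method gives a function $m$ with
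$$c\operatorname{dist}(\cdot,S)\le m\le k\operatorname{dist}(\cdot,S),$$
such that $m^*$ is a $\mu$-subsolution and $m_*$ a $\mu$-supersolution outside $S$.

The function $f_t(m^*)-m_*$ is negative on $S$ and tends to $-\infty$ at infinity. By Lemmas 3(c) and 4 it is nonpositive. Letting $t\to\infty$ shows that $m$ is continuous. It is a $\mu$-subsolution on all of $\mathbb R^2$, because a test function touching it from above on $S$ has a local minimum there.

*The large-scale estimate.* Take any point as the origin. The supersolution $m$ has no local minimum outside $S$. Therefore the component of $\{m<m(0)+1\}$ containing $0$ also contains $S$, and so it leaves the square $[-R,R]^2$. After rotating the coordinates, it contains a path $\Gamma\subset[0,R]\times[-R,R]$ that joins the two vertical sides of this rectangle.

On the strip $0<x_1<R$ put
$$w=m(0)+1+2k(\zeta_0+R).$$
The set $\{m>w\}$ misses $\Gamma$. Suppose one of its components meets $\{x_2>R\}$. That component cannot meet $\{x_2<-R\}$, since it would have to cross $\Gamma$. Also, $w-m$ tends to $+\infty$ at the sides of the strip and as $x_2\to\infty$. So the component is relatively compact in the strip, and $m-w$ has an interior maximum on it. This is impossible because $w$ is a strict supersolution.

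Hence $m\le w$ where $x_2>R$. In particular, $m\le m(0)+C$ on $\overline B_{R/4}(y)$ for $y=(R/2,2R)$. Comparison with $m(0)+C+2k|x-y|$ outside this disc gives $m(x)\le m(0)+2k|x|+C'$. The origin was arbitrary, so
$$|m(x)-m(x')|\le2k|x-x'|+C',$$
with $C'$ independent of $S$.

It follows that $\inf_y\{m(y)+2k|x-y|\}$ is a nonnegative profile outside $S$ that vanishes on $S$, with $L=\max(2k,C')$. Finally, let the discs increase to fill the half-plane complementary to $\Pi$, and take a subsequential limit. ∎

## 4. The joint process of environment and profile

In Sections 4 and 5, fix $\mu>0$ and the constant $L$ of Proposition 6.

Let $\mathcal X$ be the compact space of $L$-Lipschitz functions on $\mathbb R^2$ that vanish at $0$. The group $\mathbb R^2$ acts continuously on $\Omega\times\mathcal X$ by
$$T_x(\omega,\xi)=\big(\tau_x\omega,\ \xi(x+\cdot)-\xi(x)\big).$$
The set
$$\mathcal Y=\{(\omega,\xi):\xi\text{ is a profile in }\mathbb R^2\text{ for the environment }\omega\}$$
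is compact and invariant.

Let $\mathcal M$ be the set of invariant probability measures on $\mathcal Y$ whose first marginal is $\mathbb P$. Since $\mathbb P$ is ergodic, almost every ergodic component of a measure in $\mathcal M$ again belongs to $\mathcal M$.

For $\nu\in\mathcal M$, the map $y\mapsto\int\xi(y)\,d\nu$ is additive and continuous, so it equals $q(\nu)\cdot y$ for some vector $q(\nu)$. If $\nu$ is ergodic, the ergodic theorem shows that $\nabla\xi(N\cdot)$ converges weakly to $q(\nu)$ almost surely. Together with the Lipschitz bound, this gives
$$\xi(y)=q(\nu)\cdot y+o(|y|)\qquad\nu\text{-a.s.}\tag{5}$$

Define the deterministic sets
$$\mathcal R=\{q(\nu):\nu\in\mathcal M\text{ ergodic}\},\qquad K=\overline{\mathcal R}.$$
Fix a countable dense subset $\mathcal R_0$ of $\mathcal R$. There is an event $\Omega_\mu$ of probability one on which the structural assumptions and the following two properties hold.

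**(E1)** For every rectangle $D$, the measures $|ND|^{-1}\int_{ND}\delta_{\tau_x\omega}\,dx$ converge weakly to $\mathbb P$.

**(E2)** For every $a\in\mathcal R_0$ there is a profile $\xi_a$ in $\mathbb R^2$ with $\xi_a(y)=a\cdot y+o(|y|)$ and the following property. Given a rectangle $D$ and $\delta>0$, for all large $\ell$ and then all large $N$, the inequality
$$|\xi_a(x+y)-\xi_a(x)-a\cdot y|\le\delta(\ell+|y|)\quad\text{for all }y\in\mathbb R^2\tag{6}$$
holds for all but a fraction $\delta$ of the points $x\in ND$.

Property (E1) is the ergodic theorem. For (E2), choose an ergodic $\nu\in\mathcal M$ with slope $a$. By (5), the $\nu$-probability of (6) at $x=0$ tends to one as $\ell\to\infty$. Apply the ergodic theorem to these events, for rational $\delta$ and integer $\ell$. Then project a $\sigma$-compact set of full $\nu$-measure onto $\Omega$. The event $\Omega_\mu$ does not depend on the sequence $N$.

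Fix $\omega\in\Omega_\mu$. The next lemma is the analogue of the empirical measure lemma of [BGRS]. It applies to arbitrary profiles, which need not depend measurably on $\omega$.

**Lemma 7.** Let $D$ be an open rectangle and let $\xi_N$ be profiles in $ND$. Along a subsequence, the following hold.

(a) The averages $|ND|^{-1}\int_{ND}\nabla\xi_N$ converge to a point of $\operatorname{conv}K$.

(b) For every $\delta>0$, all large $\ell$ and then all large $N$, all but a fraction $\delta$ of the points $x\in ND$ satisfy
$$\text{for some }q\in K,\qquad\max_{|y|\le3\ell}|\xi_N(x+y)-\xi_N(x)-q\cdot y|<\delta\ell.\tag{7}$$

*Proof.* Pass to a subsequence along which the joint empirical measures
$$\nu_N=\frac1{|ND|}\int_{ND}\delta_{T_x(\omega,\xi_N)}\,dx$$
converge to some $\nu$. Spatial averaging makes $\nu$ invariant, and (E1) shows that its first marginal is $\mathbb P$.

All but a vanishing fraction of the points of $ND$ lie at distance at least $\sqrt N$ from its boundary. By stability, $\nu$ is therefore supported on $\mathcal Y$. Thus $\nu\in\mathcal M$, and $\nu$ is a mixture of ergodic measures with slopes in $\mathcal R$.

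For fixed $y$,
$$\int\xi(y)\,d\nu_N=y\cdot\frac1{|ND|}\int_{ND}\nabla\xi_N+O(1/N).$$
This proves (a).

Condition (7) at $x=0$ defines an open subset of $\mathcal X$. By (5), applied to the ergodic components, its $\nu$-measure tends to one as $\ell\to\infty$. The portmanteau theorem gives (b). ∎

**Lemma 8.** Every point of $K$ is both a $\mu$-subslope and a $\mu$-superslope. The set $K$ does not contain $0$, and it meets each ray from $0$ at most once. For each unit vector $e$ there is $q\in K$ with $q\cdot e>0$.

*Proof.* For $a\in\mathcal R_0$, the first claim follows by using $\xi_a^\pm$. A diagonal argument extends it to $K$, since $L$ is fixed.

If $0\in K$, then Lemma 5(a) with $u^\varepsilon=0$ gives $\mu\le0$, which is false.

Suppose that $q$ and $\lambda q$ belong to $K$, with $0<\lambda<1$. By Lemma 3(b), $\lambda q$ is a $\mu'$-subslope for some $\mu'<\mu$. Let $v_N$ be the corresponding subsolutions. Since $\lambda q$ is also a $\mu$-superslope, Lemma 5(a) applies to $u^\varepsilon=N^{-1}v_N(Nx)-\mu't$. It gives $\mu\le\mu'$, a contradiction.

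For the last claim, take the profile $\xi$ of Proposition 6 in $\{x\cdot e>0\}$. Let $D$ be a unit square in this half-plane with one side on its boundary. By (4), the average of $e\cdot\nabla\xi$ over $ND$ is at least $c-o(1)$. Now apply Lemma 7(a). ∎

## 5. Filling the gaps

Suppose the ray through a unit vector $e$ misses $K$. By Lemma 8, the directions of $K$ form a compact subset of $S^1$ that lies in no closed semicircle. So $e$ belongs to a complementary arc of length less than $\pi$. The endpoints of this arc are the directions of two linearly independent vectors $a_0,b_0\in K$, and
$$K\cap\{sa_0+tb_0:s,t\ge0\}=\{a_0,b_0\}.\tag{8}$$
Let $p=|p|e$ be the point where the ray meets the open segment $(a_0,b_0)$.

**Proposition 9.** The vector $p$ is both a $\mu$-subslope and a $\mu$-superslope.

The proof slides a two-parameter family of wedges, built from profiles with slopes close to $a_0$ and $b_0$, against a half-plane profile. If that profile has the wrong large-scale slope, a set of parameters of area comparable to $N^2$ produces contacts at the corner of the wedge. Lemma 7 and (8) will show that the area is much smaller.

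*Proof.* Fix $r>0$, and put
$$\Pi=\{x\cdot e>-r\},\qquad P(x)=|p|(x\cdot e+r).$$
Let $\xi_N$ be the profile of Proposition 6 in $N\Pi$. It suffices to show that $N^{-1}\xi_N(N\cdot)\to P$ locally uniformly on $\overline\Pi$. The functions $\xi_N^\pm-Nr|p|$ then have the required properties in $B_{rN}$.

Suppose instead that a subsequential limit $m$ satisfies $m(x_0)\ne P(x_0)$ at some $x_0\in\Pi$. We know that $m=0$ on $\partial\Pi$ and that $m\ge c\operatorname{dist}(\cdot,\Pi^c)$.

**Step 1. The wedges.** Choose $\beta$ strictly between $m(x_0)$ and $P(x_0)$.

- *Case 1:* if $m(x_0)<P(x_0)$, set
$$\overline U=\beta+\min\{a_0\cdot(x-x_0),\,b_0\cdot(x-x_0)\},\qquad\overline V=m.$$
- *Case 2:* if $m(x_0)>P(x_0)$, set
$$\overline U=m,\qquad\overline V=\beta+\max\{a_0\cdot(x-x_0),\,b_0\cdot(x-x_0)\}.$$

Put $T=\overline U(x_0)$ and $Z=\min(\overline U,T)-\overline V$. Since $p$ lies in the open segment $(a_0,b_0)$, there is $\theta>0$ such that
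$$\min(a_0\cdot y,b_0\cdot y)\le p\cdot y-\theta|(a_0-b_0)\cdot y|,$$
$$\max(a_0\cdot y,b_0\cdot y)\ge p\cdot y+\theta|(a_0-b_0)\cdot y|.$$
The vectors $p$ and $a_0-b_0$ are linearly independent. It follows in both cases that $Z(x_0)>0$, that $Z<0$ on $\partial\Pi$, and that $Z\to-\infty$ at infinity in $\overline\Pi$.

We can therefore choose an open rectangle $D\ni x_0$ with $\overline D\subset\Pi$, and a number $s>0$, such that
$$Z(x_0)>3s,\qquad Z<-3s\ \text{ on }\{x\in\overline D:\operatorname{dist}(x,\partial D)\le s\}.\tag{9}$$
Pass to a further subsequence given by Lemma 7. Below, constants $C$ may depend on everything chosen so far. They do not depend on the parameters $\delta,a,b,\ell,N,h$ introduced next.

Let $\delta>0$ be small. Choose $a,b\in\mathcal R_0$ within distance $\delta$ of $a_0,b_0$ respectively. Call $x\in ND$ *good* if it satisfies (7), and satisfies (6) for both $a$ and $b$. Choose $\ell\ge1/\delta$ large, and then $N$ large, so that
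$$|\{x\in ND:x\text{ is not good}\}|\le C\delta N^2.\tag{10}$$

Add constants to $\xi_a,\xi_b$, and the same constants to $\xi_a^\pm,\xi_b^\pm$, so that $\xi_a(Nx_0)=\xi_b(Nx_0)=N\beta$. For $h=(h_a,h_b)\in[0,sN]^2$ define
$$\text{Case 1:}\quad U=\min(\xi_a^++h_a,\ \xi_b^++h_b),\qquad V=\xi_N^-;$$
$$\text{Case 2:}\quad U=\xi_N^+,\qquad V=\max(\xi_a^-+h_a,\ \xi_b^-+h_b).$$
Let $\widehat U,\widehat V$ be the same expressions without the superscripts $\pm$. These functions are $L$-Lipschitz, and they differ from $U,V$ by at most $L$. For small $\delta$ and large $N$,
$$|N^{-1}U(N\cdot)-\overline U|+|N^{-1}V(N\cdot)-\overline V|\le2s\quad\text{on }\overline D.\tag{11}$$

**Step 2. Every $h$ produces a contact at the corner.** The function
$$t\mapsto\max_{N\overline D}\,\big(f_t(U)-V\big)$$
is continuous and is negative for very negative $t$. By (9) and (11), it is positive at $t=NT$. So it vanishes at some $t<NT$.

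For this $t$, the contact set $\mathcal C=\{x\in N\overline D:f_t(U)=V\}$ is nonempty and compact. By (9) and (11), it lies at distance more than $sN$ from $\partial(ND)$.

Put $W=(\xi_a+h_a)-(\xi_b+h_b)$. We claim that some $z\in\mathcal C$ satisfies
$$|W(z)|\le2L.\tag{12}$$
Otherwise $\mathcal C$ splits into two compact sets, contained in the open sets $ND\cap\{W>2L\}$ and $ND\cap\{W<-2L\}$. On each of these open sets, the wedge coincides with one of its two branches. There $V$ is a $\mu$-supersolution, and $f_t(U)$ is a $\mu'$-subsolution with $\mu'<\mu$ by Lemma 3(c). Lemma 4 forces both compact sets to be empty, a contradiction.

Choose such a point $z=z(h)$. The equality $f_t(U(z))=V(z)$ implies $U(z)\ge V(z)$ and $t\ge V(z)$. Together with $f_t(U)\le V$, this gives a constant $C_*$ such that
$$\widehat U(z)\ge\widehat V(z)-C_*,\qquad\min\{\widehat U(x),\widehat V(z)\}\le\widehat V(x)+C_*\quad(x\in ND).\tag{13}$$

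**Step 3. The contact point nearly determines $h$.** Let $\rho(z)$ be the distance from $z$ to the set of good points. Define the Lipschitz map
$$\Psi=(\xi_N-\xi_a,\ \xi_N-\xi_b):\mathbb R^2\to\mathbb R^2.$$
We claim that
$$|\Psi(z)-h|\le C\delta\big(\ell+\rho(z)\big).\tag{14}$$

We first find a point $z'\in ND$ with
$$|z'-z|\le C\delta(\ell+\rho(z)),\qquad\widehat V(z')<\widehat V(z)-C_*.\tag{15}$$

In Case 1, apply Lemma 3(a) to $\xi_N^-$ on a ball of large constant radius, and recall that $\delta\ell\ge1$.

In Case 2, fix a unit vector $w$ and $c>0$ with $a_0\cdot w\le-c$ and $b_0\cdot w\le-c$. Use (6) at good points whose distance to $z$ approaches $\rho(z)$. For $\tau>0$ this gives
$$\widehat V(z+\tau w)-\widehat V(z)\le-(c-2\delta)\tau+2\delta(\ell+\rho(z)).$$
Take $\tau=C\delta(\ell+\rho(z))$ with $C$ large, and put $z'=z+\tau w$. Since $\rho(z)\le N\operatorname{diam}D$, we have $\tau<sN$ for small $\delta$ and large $N$. So $z'\in ND$, and (15) holds.

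Now (13) at $z'$, together with (15), forces
$$\widehat U(z')\le\widehat V(z')+C_*<\widehat V(z).$$
Hence $-C_*\le\widehat U(z)-\widehat V(z)\le L|z-z'|$. In view of (12), the three numbers
$$\xi_N(z),\qquad\xi_a(z)+h_a,\qquad\xi_b(z)+h_b$$
differ by at most $C\delta(\ell+\rho(z))$. This is (14).

**Step 4. Contacts far from good points.** Consider the parameters $h$ for which $\rho(z(h))\ge\ell$. Put $c_1=s/\operatorname{diam}D<1$. The balls $B_{c_1\rho(z)}(z)$ around their contact points lie in $ND$ and contain no good point.

By the Vitali covering lemma there is a disjoint subfamily, with centres $z_i$, such that each ball meets a selected ball of at least half its radius. Thus each of these contact points $z$ satisfies, for some $i$,
$$\rho(z)\le2\rho(z_i),\qquad|z-z_i|\le3\rho(z_i).$$
By (14), the corresponding $h$ lies within distance $C\rho(z_i)$ of $\Psi(z_i)$. By disjointness and (10), the outer measure of this set of parameters is at most
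$$C\sum_i\rho(z_i)^2\le C\delta N^2.\tag{16}$$

**Step 5. Contacts near good points.** Suppose that $\rho(z)<\ell$. Choose a good point within distance $\ell$ of $z$, and let $q\in K$ be its slope from (7). On $B_{2\ell}(z)$, the increments of $\xi_N,\xi_a,\xi_b$ differ by at most $C\delta\ell$ from those of the linear functions with slopes $q,a_0,b_0$.

Insert this and (14) into (13) at the point $z+\ell y$, and divide by $\ell$. For all $|y|\le1$ we obtain
$$\text{Case 1:}\quad\min(a_0\cdot y,\ b_0\cdot y,\ 0)\le q\cdot y+C\delta;$$
$$\text{Case 2:}\quad\min(q\cdot y,\ 0)\le\max(a_0\cdot y,\ b_0\cdot y)+C\delta.$$

With $\delta=0$, either family of inequalities implies that $q\cdot y\ge0$ whenever $a_0\cdot y>0$ and $b_0\cdot y>0$. (In Case 2, apply the inequality to $-y$.) This puts $q$ in the cone generated by $a_0$ and $b_0$, so $q\in\{a_0,b_0\}$ by (8). Since $K$ is compact, for positive $\delta$ we get
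$$\operatorname{dist}(q,\{a_0,b_0\})\le\eta(\delta),$$
where $\eta(\delta)\to0$ as $\delta\to0$, and $\eta$ does not depend on $\ell,N,h$.

Consequently one coordinate of $\Psi$ oscillates by at most $C(\delta+\eta(\delta))\ell$ on $B_{2\ell}(z)$. The other oscillates by at most $C\ell$.

Cover $ND$ by at most $CN^2/\ell^2$ squares of side $\ell$. A square that contains such a contact point $z$ lies in $B_{2\ell}(z)$. By (14), all parameters whose contact point lies in this square and has $\rho<\ell$ belong to one rectangle of area $C(\delta+\eta(\delta))\ell^2$. Summing over the squares, the parameters with $\rho(z(h))<\ell$ have outer measure at most
$$C(\delta+\eta(\delta))N^2.\tag{17}$$

Every $h\in[0,sN]^2$ is counted in (16) or (17). Therefore $s^2\le C(\delta+\eta(\delta))$, which is false for small $\delta$. ∎

## 6. Proof of Theorem 1

For $\mu>0$ and $e\in S^1$, let $r_\mu(e)e$ be the point of $K$ on the ray through $e$, if there is one. Otherwise let it be the point $p$ of Section 5. The function $r_\mu>0$ is deterministic and does not depend on the sequence $N$. Define $\overline H(0)=0$ and, for $p\ne0$,
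$$\overline H(p)=\inf\{\mu\in\mathbb Q_{>0}:|p|\le r_\mu(p/|p|)\}.$$

Fix $\omega\in\bigcap_{\mu\in\mathbb Q_{>0}}\Omega_\mu$. By Lemma 8 and Proposition 9, $r_\mu(e)e$ is both a $\mu$-subslope and a $\mu$-superslope. By Lemma 3(b), shorter vectors on the same ray are $\mu$-subslopes and longer ones are $\mu$-superslopes. The vector $0$ is always a $\mu$-subslope. Hence every $p$ has the following two properties:

1. It is a $\mu$-superslope for every rational $\mu\in(0,\overline H(p))$.
2. If $\overline H(p)<\infty$, it is a $\mu$-subslope for positive rationals $\mu$ arbitrarily close to $\overline H(p)$.

**Finiteness.** Apply Lemma 5(a) to $u^\varepsilon=p\cdot x-t\sup_yH(p,y)$. With property 1, this gives $\overline H(p)\le\max(0,\sup_yH(p,y))<\infty$.

**Continuity.** Let $p$ be a $\mu$-subslope with $\mu<\overline H(p)+\delta$, and take $\kappa$ from Lemma 5(b). Suppose that $|p'-p|<\kappa$ and that $p'$ is a $\mu'$-superslope, with supersolutions $v_N$. Applying the lemma to $N^{-1}v_N(Nx)-\mu't$ gives $\mu'\le\mu+\delta$. Thus $\overline H(p')\le\overline H(p)+2\delta$.

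When $\overline H(p)>0$, the symmetric argument with Lemma 5(a) gives lower semicontinuity at $p$. When $\overline H(p)=0$, lower semicontinuity follows from $\overline H\ge0$.

**The initial condition.** Approximate $g$ uniformly by smooth functions with bounded first and second derivatives. Comparison with the resulting classical barriers gives, for every $\delta>0$ and $\varepsilon\le1$,
$$|u^\varepsilon(x,t)-g(x)|\le\delta+C_\delta t.\tag{18}$$
The upper and lower half-relaxed limits $\overline u,\underline u$ along our sequence satisfy the same bound.

**The limit equation.** Property 2 and Lemma 5(b) show that $\underline u$ is a supersolution of (2). Property 1 and Lemma 5(a) give the subsolution inequality for $\overline u$ at test gradients where $\overline H>0$. It remains to show that $\partial_t\phi\le0$ at any strict local maximum $(x_0,t_0)$ of $\overline u-\phi$.

In cases (G) and (V) we have $H\ge0$. At nearby maxima of $(u^\varepsilon)^*-\phi$ this gives $\partial_t\phi\le C\varepsilon$, and we pass to the limit.

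In case (S), fix $\delta>0$. By (E1) and the normalization of $H$, there are points $y_N\to x_0$ with $H(0,Ny_N)>-\delta$. Fix a large constant $k$. Along a subsequence,
$$(u^\varepsilon)^*-\phi-k\sqrt{|x-y_N|^2+N^{-4}}$$
has local maxima at points $(x_N,t_N)\to(x_0,t_0)$. Let $p_N$ be the test gradient there.

If $|x_N-y_N|\ge N^{-2}$, then $|p_N|\ge k/\sqrt2-C$, so $H(p_N,Nx_N)\ge0$ by coercivity. Otherwise
$$H(p_N,Nx_N)\ge H(0,Nx_N)\ge-\delta-C/N.$$
In either case the subsolution inequality gives $\partial_t\phi(x_0,t_0)\le\delta$. Let $\delta\to0$.

**Conclusion.** The standard comparison principle for (2), with $\overline H$ continuous and independent of $x$, applies to semicontinuous sub- and supersolutions satisfying (18). It gives $\overline u\le\underline u$. Hence $u^\varepsilon$ converges locally uniformly to the solution of (2). The sequence $\varepsilon\to0$ was arbitrary, so the full limit exists.

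In case (G), multiplying a solution of (1) by $\lambda>0$ gives a solution with data $\lambda g$. Taking $g$ linear shows that $\overline H$ is 1-homogeneous. Lemma 5(b), applied to $p\cdot x-c_0|p|t$, gives $\overline H(p)\ge c_0|p|$. ∎

## 7. Proof of Theorem 2

We turn the time variable of Ziliotto's example into a third space variable.

Ziliotto [Z] constructs an ergodic random Hamiltonian $H_Z(p,x)$ on $\mathbb R^2\times\mathbb R^2$ that is uniformly Lipschitz and coercive, with $H_Z(0,\cdot)$ uniformly bounded. The solution of
$$\partial_su+H_Z(\nabla u,x)=0,\qquad u(\cdot,0)=0,$$
satisfies almost surely
$$\liminf_{s\to\infty}\frac{u(0,s)}s=1,\qquad\limsup_{s\to\infty}\frac{u(0,s)}s=2.\tag{19}$$
By coercivity, $u$ has a deterministic Lipschitz constant $M$. The law in [Z] is $\mathbb Z^2$-stationary. An independent uniform shift makes it $\mathbb R^2$-stationary and ergodic, and does not affect (19).

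Let $G=\chi(p)H_Z$, where $\chi$ is smooth, compactly supported and equal to $1$ on $\overline B_M$. Choose $\Theta>M$ so large that
$$\lambda\mapsto\Theta\lambda-\lambda G(p/\lambda,x)$$
has derivative in $[\Theta/2,2\Theta]$ almost everywhere on $(0,\infty)$, for all $p$ and $x$. This function extends continuously by $0$ at $\lambda=0$.

For $r\in\mathbb R$, let $\lambda(p,r,x)\ge0$ be the unique point where this function equals $|r|$. Then $\lambda$ is 1-homogeneous and Lipschitz in $(p,r)$, is comparable to $|r|$, and is $C|r|$-Lipschitz in $x$. Define
$$\mathcal H\big((p,r),(x,s)\big)=\max\Big\{\lambda(p,r,x),\ \frac{|p|}{2M}\Big\}.$$
This is a stationary ergodic Hamiltonian on $\mathbb R^3$ that satisfies (G) and (S) with $\sigma=0$. For $|p|\le M$ and $r>0$, the quantity $\mathcal H-1$ has the same sign as $r-\Theta+H_Z(p,x)$.

It follows that $m(x,s)=\Theta s+u(x,s)$ solves $\mathcal H(\nabla m,\cdot)=1$ in $\{s>0\}$. Extend $m$ by zero to $\{s\le0\}$, and put $w=(m-t)_+$. Then
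$$\partial_tw+\mathcal H(\nabla w,\cdot)=0\quad\text{in }\mathbb R^3\times(0,\infty).$$
Where $s>0$, this is the invariance of geometric equations under nondecreasing relabelling. Near every other point, $w$ vanishes identically.

Let $U$ solve the same equation with initial datum $g(x,s)=s_+$. Since $(\Theta-M)g\le m\le(\Theta+M)g$, comparison gives
$$(\Theta-M)U\le w\le(\Theta+M)U.$$
The solution of the $\varepsilon$-problem with datum $g$ is $u^\varepsilon=\varepsilon U(\cdot/\varepsilon)$. At the point $(x,s,t)=(0,1,\Theta+\frac32)$, it therefore lies between two positive constant multiples of
$$\big(\varepsilon u(0,1/\varepsilon)-\tfrac32\big)_+.$$
By (19), its lower limit is zero and its upper limit is positive, almost surely.

For $d>3$, let $p'$ denote the additional gradient variables, and replace $|p|/(2M)$ by $|(p,p')|/(2M)$ in the definition of $\mathcal H$. The same solutions give the same conclusion. ∎
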